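\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{enumerate}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Grp}{\mathcal{G}}
\newcommand{\Lab}{\mathcal{L}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\refl}{\mathsf{R}}
\newcommand{\Dbar}{\overline{D}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}

\title{Free boundary minimal disc stackings in the $3$-ball with prescribed numbers of layers and bridges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

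\begin{abstract}
For all $N\ge2$ and $m\ge3$, and also for $m=2$ when $N$ is odd, we construct an embedded free boundary minimal surface in the unit three-ball with the topology and symmetries of $N$ discs, each joined to the next by $m$ bridges. For odd $N$ the boundary is connected. The area is asymptotic to $2m\arctan\frac{\pi N}{2m}$ as $m+N\to\infty$, and so can grow like the square root of the genus. The family interpolates between the equatorial disc with multiplicity $N$ and the union of $m$ discs through a diameter.
\end{abstract}

\maketitle

\section{Introduction}
\label{S:intro}

\subsection*{The general framework}

A compact surface in the closed Euclidean unit ball $\B^3$ is a free boundary minimal surface if its mean curvature vanishes and its boundary lies on $\partial\B^3$, which it meets at right angles. Much of the current interest in these surfaces stems from the work of Fraser and Schoen \cite{FS1,FS2} relating them to Steklov eigenvalues. See \cite{Li} for a survey and the introduction of \cite{PSW} for a recent account of the known constructions.

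The first embedded examples with connected boundary, other than the equatorial disc $\B^2$, are due to Kapouleas and Wiygul \cite{KW}. They glued together three copies of $\B^2$, using $m$ half-catenoidal bridges between adjacent copies. For all large $m$ they obtained a surface of genus $m-1$, and these surfaces tend to $\B^2$ with multiplicity three. Folha, Pacard, and Zolotareva \cite{FPZ} had earlier treated two copies. The extension to $N$ copies, proposed in \cite{KW}, was carried out by Carlotto, Schulz, and Wiygul \cite{CSW}, whose \emph{disc stackings} exist for every $N\ge2$ once $m$ exceeds an unspecified threshold $m_0(N)$.

Variational methods need no such threshold, but have so far been confined to few layers. Using equivariant min-max theory, Carlotto, Franz, and Schulz \cite{CFS} found surfaces with connected boundary and any genus, which also tend to the triple disc \cite{Franz}. Franz and Schulz \cite{FrS} treated two layers. It is shown in \cite{CSW} that the stackings have equivariant index at least $\lfloor N/2\rfloor$, so one-parameter min-max schemes cannot produce them when $N\ge4$. Karpukhin, Kusner, McGrath, and Stern \cite{KKMS} realized every orientable topological type by equivariant eigenvalue optimization, with surfaces of area less than $2\pi$.

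A different source of examples with connected boundary was announced by Kapouleas and Li \cite{KL}, namely the desingularization of two orthogonal discs. An extension to more discs through a common diameter is mentioned in \cite{Li}. We are not aware of a published proof of these gluing constructions.

\subsection*{Brief discussion of the results}

We remove the largeness assumption from the existence theorems of \cite{KW} and \cite{CSW}. The number of layers may then be comparable to the number of bridges, or much larger. It turns out that stackings and desingularizations are the two extremes of a single family.

\begin{theorem}[Main Theorem]
\label{mainIntro}
Let $m,N\ge2$ be integers, with $m\ge3$ if $N$ is even. There is a compact, connected, embedded, two-sided free boundary minimal surface $\Sigma[m,N]\subset\B^3$ with the following properties.
\begin{enumerate}[(i)]
\item For odd $N$ it has connected boundary and genus $\frac12(m-1)(N-1)$, and is invariant under the antiprismatic group of order $4m$. For even $N$ it has $m$ boundary components and genus $\frac12(m-1)(N-2)$, and is invariant under the prismatic group of order $4m$.
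\item Its area satisfies
\[
2m\arctan\frac{\pi N}{2m}\le\abs{\Sigma[m,N]}<\pi\min\{m,N\},
\]
and the ratio of the area to the lower bound tends to $1$ as $m+N\to\infty$.
\item For fixed $N$ and $m\to\infty$ it converges as a varifold to $\B^2$ with multiplicity $N$, and its boundary length tends to $2\pi N$.
\item For fixed $m$ and odd $N\to\infty$ it converges as a varifold to the union of $m$ discs meeting at equal angles along a diameter.
\end{enumerate}
\end{theorem}

Taking $N=3$ gives surfaces with the topology, symmetries, and limit of those in \cite{KW}, for every $m\ge2$. For $N\ge4$ and $m\ge3$ such surfaces were, to our knowledge, available only when $m>m_0(N)$.

The full statement, Theorem \ref{mainthm}, also identifies the limit of $\frac1{2m}\Sigma[m,N]$ when $m$ and $N$ grow proportionally. This limit is a diffuse varifold, made of horizontal discs inside a vertical cylinder and of pieces of meridian half planes outside it.

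\begin{remark}
For odd $m=N$ the surface has connected boundary, genus $\gamma=\frac12(m-1)^2$, and area greater than $2m>\sqrt{8\gamma}$. The stackings of \cite{CSW} have unbounded area, but their theorem gives no rate of growth. The general upper bound of Fraser and Li \cite{FL} is linear in $\gamma$.
\end{remark}

\begin{remark}
The topological double of $\Sigma[m,N]$ has genus $(m-1)(N-1)$, and the family may be viewed as a free boundary counterpart of Lawson's surfaces $\xi_{m-1,N-1}$ \cite{Lawson}. When $\min\{m,N\}=2$ the area is below $2\pi$, and the surfaces may well be among those studied in \cite{KKMS,KMS}. We do not prove that any $\Sigma[m,N]$ coincides with a previously constructed surface. We also do not treat $m=2$ with $N$ even.
\end{remark}

\subsection*{Outline of the approach}

The vertical planes of symmetry cut a stacking into $2m$ congruent pieces. Each is conformally a half disc with $N$ marked points on its diameter, and the intervals between these points lie alternately in two planes. For fixed marked points we minimize the Dirichlet energy among maps with these boundary conditions which send the semicircle to the unit sphere. A suitably normalized minimizer is unique. We then maximize its energy over the positions of the points. A folding argument shows that no points are lost at the maximum, and the corresponding map is conformal. Embeddedness follows from the maximum principle, and the area estimates from explicit comparisons.

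Varying first the map and then the conformal structure is classical; see \cite{Courant}. Our scheme is closest to equivariant eigenvalue optimization \cite{FS2,KKMS} and its formulation through harmonic maps \cite{KS}. From there we take the ideas of maximizing over conformal structures and of excluding degeneration by a strict inequality. The difference is that we prescribe the target $\R^3$ and the group action on it from the start, so we need no multiplicity bound for the full first Steklov eigenspace. Nodal domain arguments on fundamental pieces of symmetric minimal surfaces appear in \cite{ChS,KM}, and our use of them is in the tradition of Rad\'o's theorem on graphs.

\subsection*{Organization of the presentation}

Section \ref{nc} fixes notation. Section \ref{S:dom} introduces the domains of our maps, and Section \ref{S:min} studies the minimizers. Section \ref{S:max} selects the conformal structure. Embeddedness is proved in Section \ref{S:emb} and the energy is estimated in Section \ref{S:en}. Section \ref{end} computes the limits and proves the main theorem.

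\section{Notation and conventions}
\label{nc}

Throughout, $m$ and $N$ are as in Theorem \ref{mainIntro} and $\alpha:=\pi/m$. We identify $\R^3$ with $\C\times\R$ and write maps into it as $u=(f,z)$, with $f=x+iy$. We call $(f,0)$ and $(0,z)$ the \emph{horizontal} and \emph{vertical} parts of $u$. Set
\[
W:=\{re^{i\theta} : r\ge0,\ \abs{\theta}\le\alpha/2\},\qquad \ell_\pm:=e^{\pm i\alpha/2}\R,
\]
\[
y_\pm:=\mp\im\bigl(e^{\mp i\alpha/2}f\bigr),\qquad x_\varphi:=\re\bigl(e^{-i\varphi}f\bigr)\quad\text{for }\abs\varphi\le\alpha/2 .
\]
Thus $y_\pm$ is the signed distance from $f$ to $\ell_\pm$. Since $\alpha\le\pi/2$, all of these functions are nonnegative when $f\in W$.

Let $\refl_\pm$ be the reflection through the plane $\ell_\pm\times\R$. These two reflections generate a dihedral group $\Grp^+$ of order $2m$, and each orbit of $\Grp^+$ meets $W\times\R$ exactly once. Let
\[
\tau(f,z):=(f,-z)\ \text{ for even }N,\qquad \tau(f,z):=(\bar f,-z)\ \text{ for odd }N .
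\]
The group $\Grp$ generated by $\Grp^+$ and $\tau$ has order $4m$. It is prismatic for even $N$ and antiprismatic for odd $N$. Our assumption on $(m,N)$ says exactly that
\begin{equation}
\label{irred}
\text{$\Grp$ preserves no line through the origin in $\C\times\{0\}$.}
\end{equation}

We write $\zeta=\xi+i\eta$ and $D:=\{\abs\zeta<1,\ \eta>0\}$. The boundary of $D$ consists of $I:=[-1,1]$ and the closed semicircle $S$. We set $\iota(\zeta):=-\bar\zeta$, denote outward conormals by $\nu$, and define
\[
E(u):=\frac12\int_D\abs{\nabla u}^2 .
\]
Boundary values of $H^1$ maps are understood as traces. Surfaces are identified with their varifolds.

\section{The domain surfaces}
\label{S:dom}

\subsection*{Construction}

A \emph{labelling} is a step function $\sigma:I\to\{+,-\}$ with finitely many jumps, all in $(-1,1)$, such that $\sigma(-\xi)=(-1)^N\sigma(\xi)$. It is left undefined at the jumps. The number $n(\sigma)$ of jumps has the parity of $N$. Let $\Lab$ be the set of labellings with $n(\sigma)\le N$.

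We write $\sigma_k\to\sigma$ if there is a finite symmetric set $Z\subset I$ such that, outside any given neighborhood of $Z$, we have $\sigma_k=\sigma$ for all large $k$. Every sequence in $\Lab$ has a subsequence converging in $\Lab$, as one sees by taking limits of the jumps.

For $n(\sigma)\ge1$ let $M_\sigma$ be the quotient of $\Grp^+\times\Dbar$ by the identifications
\[
(\mathfrak g,\xi)\sim(\mathfrak g\refl_\pm,\xi)\qquad\text{for $\xi$ in the closure of }\{\sigma=\pm\}.
\]
We identify $\Dbar$ with $\{\mathrm{id}\}\times\Dbar$. Two copies of $\Dbar$ meet along each interval of $I$, and we extend the conformal structure across it by reflection. At a jump $t$ all $2m$ copies meet, in the same cyclic order as the wedges $\mathfrak gW$, and $(\zeta-t)^{1/m}$ extends to a local conformal coordinate. In this way $M_\sigma$ is a compact surface with smooth boundary and a conformal structure. The group $\Grp$ acts on it conformally: $\Grp^+$ acts on the first factor, and $\tau(\mathfrak g,\zeta):=(\tau\mathfrak g\tau,\iota\zeta)$. Near $\partial M_\sigma$ we use the Euclidean metric of the copies of $\Dbar$.

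\begin{prop}[Topology of the domain surfaces]
\label{top}
Let $n=n(\sigma)\ge1$. Then $M_\sigma$ is connected and orientable. For odd $n$ it has connected boundary and genus $\frac12(m-1)(n-1)$. For even $n$ it has $m$ boundary components and genus $\frac12(m-1)(n-2)$.
\end{prop}

\begin{proof}
All copies of $\Dbar$ share a point, and they can be oriented coherently according to the sign of $\det\mathfrak g$. There are $n+2m$ vertices, $m(n+1)+2m$ edges, and $2m$ faces, so the Euler characteristic is $m+n-mn$. The boundary components correspond to the cosets in $\Grp^+$ of the subgroup generated by $\refl_{\sigma(1)}$ and $\refl_{\sigma(-1)}$. This subgroup has index $1$ for odd $n$ and index $m$ for even $n$. The genus follows.
\end{proof}

\subsection*{Equivariant maps}

For any labelling $\sigma$ we define
\[
\begin{aligned}
\Hcal_\sigma&:=\{u\in H^1(D;\R^3) : u\circ\iota=\tau u,\ \ y_\pm=0\text{ on }\{\sigma=\pm\}\},\\
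\Acal_\sigma&:=\{u\in\Hcal_\sigma : \abs u=1\text{ on }S\},\qquad\qquad e(\sigma):=\inf_{\Acal_\sigma}E .
\end{aligned}
\]
The map $(\eta,\xi)$ belongs to every $\Acal_\sigma$. If $n(\sigma)=0$, then $\Acal_\sigma$ contains the constant map $(e^{\pm i\alpha/2},0)$ and $e(\sigma)=0$.

If $n(\sigma)\ge1$, then $\Hcal_\sigma$ contains no nonzero constant. In this case the rule $u(\mathfrak g,\zeta):=\mathfrak gu(\zeta)$ identifies $\Hcal_\sigma$ with the space of $\Grp$-equivariant maps in $H^1(M_\sigma;\R^3)$. If such a map is smooth on $M_\sigma$, then at each jump $t$
\begin{equation}
\label{vertex}
f(t)=0\qquad\text{and}\qquad \abs{\nabla u}=O\bigl(\abs{\zeta-t}^{\frac1m-1}\bigr)\text{ in }D .
\end{equation}
Moreover, on $\{\sigma=\pm\}$ the vector $u_\xi$ is tangent to $\ell_\pm\times\R$ and the vector $u_\eta$ is normal to it.

We call $u\in\Hcal_\sigma$ \emph{normalized} if $f\in W$ and $\xi z\ge0$ on $D$. Every map can be normalized as follows. Let $p:\R\to[-\alpha/2,\alpha/2]$ be the continuous $\pi$-periodic function which is the identity on $[-\alpha/2,\alpha/2]$ and affine on $[\alpha/2,\pi-\alpha/2]$. It is odd and $1$-Lipschitz. Hence $\Phi(re^{i\theta}):=re^{ip(\theta)}$ is $1$-Lipschitz, commutes with conjugation, and maps $\ell_\pm$ into $\ell_\pm$. For $u\in\Hcal_\sigma$ the map $u^\sharp:=(\Phi\circ f,\ \sgn(\xi)\abs z)$ is therefore a normalized element of $\Hcal_\sigma$, and
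\begin{equation}
\label{sharp}
\abs{u^\sharp}=\abs u,\qquad \abs{\nabla u^\sharp}\le\abs{\nabla u}.
\end{equation}

\section{The minimizing maps}
\label{S:min}

In this section $\sigma$ is a labelling with $n(\sigma)\ge1$, and $M:=M_\sigma$.

\subsection*{Existence and positivity}

We use the regularity theorem for weakly harmonic maps with free boundary \cite{Scheven,LP}, in the following form. \emph{Let $M$ be a compact Riemannian surface with smooth boundary, and let $u\in H^1(M;\R^3)$ satisfy $\abs u=1$ on $\partial M$. If $\int_M\nabla u\cdot\nabla\phi=0$ for all $\phi\in H^1\cap L^\infty$ with $\phi\cdot u=0$ on $\partial M$, then $u$ is smooth up to the boundary.}

\begin{prop}[Existence and regularity of minimizers]
\label{exist}
The infimum $e(\sigma)$ is positive and is attained by a normalized map. Every minimizer $u$ is smooth and harmonic on $M$, satisfies $\abs u<1$ in the interior of $M$, and satisfies
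\begin{equation}
\label{EL}
\partial_\nu u=wu\ \text{ on }\partial M,\qquad\text{where $w$ is smooth, }\ w>0,\ \text{ and }\int_Sw=2e(\sigma).
\end{equation}
\end{prop}

\begin{proof}
A minimizing sequence is bounded in $H^1$, and $\Acal_\sigma$ is weakly closed because the trace operator is compact. So a minimizer $u$ exists. It is not constant, and by \eqref{sharp} $u^\sharp$ is a minimizer too.

Replacing a test map $\phi$ on $M$ by its equivariant average does not change $\int_M\nabla u\cdot\nabla\phi$, and it preserves the condition $\phi\cdot u=0$ on $\partial M$. It therefore suffices to consider equivariant $\phi$. Those supported in the interior show that $u$ is harmonic, so $\abs u\le1$. If $\phi\in H^1\cap L^\infty$ is equivariant and $\phi\cdot u=0$ on $\partial M$, then
\begin{equation}
\label{var}
u_s:=\frac{u+s\phi}{\sqrt{1+s^2\abs\phi^2}}\in\Acal_\sigma .
\end{equation}
Differentiating $E(u_s)$ at $s=0$ verifies the hypothesis of the regularity theorem. Thus $u$ is smooth and $\partial_\nu u=wu$ for a smooth invariant function $w$. The strong maximum principle and the Hopf lemma, applied to $\abs u^2$, give $\abs u<1$ in the interior and $w>0$. Green's formula gives the integral of $w$.
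\end{proof}

\begin{lemma}[Positivity]
\label{pos}
Let $v=(f,z)\in\Hcal_\sigma$ be normalized, smooth and harmonic on $M$, and satisfy $\partial_\nu v=\lambda v$ on $\partial M$ for some function $\lambda$.
\begin{enumerate}[(i)]
\item If $z\not\equiv0$, then $z>0$ on $\Dbar\cap\{\xi>0\}$.
\item If $f\not\equiv0$, then $y_+,y_->0$ on $\Dbar\setminus I$, and the only zeros of $f$ in $\Dbar$ are the jumps of $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose a linear function of $v$ is nonnegative near a point of $M$ and vanishes at that point. By the strong maximum principle, or by the Hopf lemma and the boundary condition, it vanishes near that point. It then vanishes on all of $M$. This proves (i), since $z$ is $\Grp^+$-invariant.

If $f\not\equiv0$, then $f(M)$ spans $\C$ by \eqref{irred}. So none of the functions $y_\pm$ and $x_\varphi$ vanishes identically. The set $\Dbar\setminus I$ is open in $M$, and therefore $y_\pm>0$ there. The function $x_{\pm\alpha/2}$ is invariant under $\refl_\pm$. It is thus nonnegative on a neighborhood in $M$ of each point of $\{\sigma=\pm\}$, and hence positive at that point.
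\end{proof}

\subsection*{The linearized problem}

Let $u=(f,z)$ be a normalized minimizer, with $w$ as in \eqref{EL}. For $v\in\Hcal_\sigma$ set
\begin{equation}
\label{Q}
Q(v):=\int_D\abs{\nabla v}^2-\int_Sw\abs v^2,\qquad\text{so that}\quad Q(v)=2E(v)-2e(\sigma)\ \text{ for }v\in\Acal_\sigma .
\end{equation}
The horizontal and vertical subspaces of $\Hcal_\sigma$ are $Q$-orthogonal. By Green's formula $Q$ vanishes on $(f,0)$ and on $(0,z)$.

\begin{prop}[Stability and uniqueness]
\label{unique}
\begin{enumerate}[(i)]
\item $Q\ge0$ on $\Hcal_\sigma$.
\item The null space of $Q$ meets each of the horizontal and vertical subspaces in dimension at most one.
\item There is exactly one normalized minimizer, which we denote by $u_\sigma$.
\item If $\sigma_k\to\sigma$ and $v_k\in\Acal_{\sigma_k}$ are normalized with $\limsup E(v_k)\le e(\sigma)$, then $v_k\to u_\sigma$ in $H^1(D)$.
\end{enumerate}
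\end{prop}

\begin{proof}
Fix one of the two subspaces, and let $u'$ be the part of $u$ lying in it. Let $\lambda$ be the infimum of $\int_D\abs{\nabla v}^2/\int_Sw\abs v^2$ over this subspace. It is attained, by compactness of the trace. By averaging as before and linear elliptic regularity, every minimizer $v$ of the quotient is smooth and harmonic on $M$, with $\partial_\nu v=\lambda wv$. By \eqref{sharp} $v^\sharp$ is also a minimizer, so Lemma \ref{pos} gives
\begin{equation}
\label{eval}
\abs{v(1)}=\abs{v^\sharp(1)}\ne0 .
\end{equation}

Suppose $u'\not\equiv0$. Green's formula yields $(\lambda-1)\int_Sw\,v^\sharp\cdot u'=0$. The integrand is nonnegative because $\alpha\le\pi/2$. It is positive at $\zeta=1$, where $v^\sharp$ and $u'$ are nonzero vectors on the same ray. Hence $\lambda=1$.

Since $z(i)=0$ we have $\abs{f(i)}=1$. The only remaining case is therefore that of the vertical subspace with $z\equiv0$. Here we take $\phi=v$ in \eqref{var} and find $2E(u_s)=2E(u)+s^2Q(v)+O(s^3)$. Hence $\lambda\ge1$, and (i) is proved.

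A nonzero null vector in either subspace minimizes the quotient. By \eqref{eval}, evaluation at $\zeta=1$ is then injective on the null vectors of that subspace. It takes values in a line, which proves (ii).

Let $(\tilde f,\tilde z)$ be another normalized minimizer. By \eqref{Q} and (i) both of its parts are null. By (ii) $\tilde f$ is a nonnegative multiple of $f$, and evaluating at $i$ gives $\tilde f=f$. The constraint and the normalization now give $\tilde z=z$ on $\partial M$, and hence on $M$. This proves (iii).

In (iv) every weak subsequential limit is a normalized element of $\Acal_\sigma$ with energy at most $e(\sigma)$, so it equals $u_\sigma$. The energies converge, so the convergence is strong.
\end{proof}

\section{The maximizing labelling}
\label{S:max}

\subsection*{Existence and the number of jumps}

\begin{lemma}[Existence of a maximum]
\label{usc}
The function $e$ attains its maximum on $\Lab$.
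\end{lemma}

\begin{proof}
It suffices to show that $\limsup e(\sigma_k)\le e(\sigma)$ whenever $\sigma_k\to\sigma$. Let $Z$ be the exceptional set of the convergence. Let $u=(f,z)$ be a normalized minimizer for $\sigma$, constant if $n(\sigma)=0$.

Points have zero capacity. So for small $\delta>0$ there is an $\iota$-invariant Lipschitz function $\psi:\Dbar\to[0,\pi/2]$ which equals $\pi/2$ near $Z$, is supported within distance $\delta$ of $Z$, and satisfies $\int\abs{\nabla\psi}^2\to0$ as $\delta\to0$. Define $u_\delta=(f_\delta,z_\delta)$ by $f_\delta:=f\cos\psi$ and
\[
z_\delta:=\sgn(\xi)\sqrt{z^2+\abs f^2\sin^2\psi}\ \text{ within distance $\delta$ of }\pm1,\qquad z_\delta:=z\ \text{ elsewhere}.
\]
Then $\abs{u_\delta}=1$ on $S$ and $f_\delta=0$ near $Z$, so $u_\delta\in\Acal_{\sigma_k}$ for large $k$. Off the support of $\psi$ we have $u_\delta=u$, and on it $\abs{\nabla u_\delta}\le C(\abs{\nabla u}+\abs{\nabla\psi})$. Hence $E(u_\delta)\to e(\sigma)$ as $\delta\to0$.
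\end{proof}

From now on $\sigma$ denotes a maximizer of $e$ on $\Lab$. Since $e$ is positive on labellings with a jump, $n(\sigma)\ge1$. We write $u=(f,z):=u_\sigma$, and $w$ and $Q$ refer to this map.

\begin{prop}[No jumps are lost]
\label{full}
The maximizer satisfies $n(\sigma)=N$.
\end{prop}

\begin{proof}
Otherwise $n(\sigma)\le N-2$. For small $\epsilon>0$ let $\sigma_\epsilon$ be obtained by reversing the sign of $\sigma$ on $\{\abs\xi>1-\epsilon\}$. Then $\sigma_\epsilon\in\Lab$, so $u_\epsilon=(f_\epsilon,z_\epsilon):=u_{\sigma_\epsilon}$ has energy at most $e(\sigma)$. By Proposition \ref{unique}(iv), $u_\epsilon\to u$ in $H^1$ as $\epsilon\to0$.

We may assume $\sigma(1)=+$, since conjugating $f$ reverses all labels. Lemma \ref{pos} then gives $\im f(1)>0$. By Fubini's theorem there are a radius $\delta\in(0,1)$ and a sequence $\epsilon\to0$ with these properties:
\begin{itemize}
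\item the set $U:=\Dbar\cap\{\abs{\zeta-1}\le\delta\}$ contains no jump of $\sigma$, and $\im f>0$ on $U$;
\item $u_\epsilon\to u$ uniformly on the arc $\Dbar\cap\{\abs{\zeta-1}=\delta\}$.
\end{itemize}
Fix $\epsilon<\delta$ such that $\im f_\epsilon>0$ on this arc. Define $\tilde u=(\tilde f,z_\epsilon)$ by replacing $\im f_\epsilon$ with $\abs{\im f_\epsilon}$ on $U$ and making the symmetric change on $\iota U$.

This folding maps $W\cap\ell_-$ to $W\cap\ell_+$. Thus $\tilde u$ is a normalized element of $\Acal_\sigma$, and $E(\tilde u)=E(u_\epsilon)\le e(\sigma)$. By uniqueness $\tilde u=u$, so $\abs f=\abs{f_\epsilon}$ on $\Dbar$. But $f_\epsilon(1-\epsilon)=0$ by \eqref{vertex}, whereas $f(1-\epsilon)\ne0$.
\end{proof}

\subsection*{Conformality}

\begin{prop}[Vanishing of the Hopf differential]
\label{conf}
The map $u$ is weakly conformal, and $z\not\equiv0$.
\end{prop}

\begin{proof}
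The function
\[
q:=u_\zeta\cdot u_\zeta=\tfrac14\bigl(\abs{u_\xi}^2-\abs{u_\eta}^2-2i\,u_\xi\cdot u_\eta\bigr)
\]
is holomorphic and integrable on $D$, and it is real on $I$ away from the jumps. By reflection it extends meromorphically to the unit disc, continuously up to the unit circle. Its only singularities are at the jumps, where it has at most simple poles with real residues. The relation $u\circ\iota=\tau u$ implies that $q$ is even, so there is no pole at $0$.

Let $t>0$ be a jump. Take a cutoff function $\chi$, radial about $t$, which equals $1$ near $t$ and has small support. Set $Y:=\chi-\chi\circ\iota$ and $\phi_s(\zeta):=\zeta+sY(\zeta)$. For small $\abs s$ this is a diffeomorphism of $\Dbar$ which commutes with $\iota$ and is the identity near $S$ and near $\{\xi=0\}$. Hence $\sigma_s:=\sigma\circ\phi_s^{-1}\in\Lab$. For all $v\in H^1(D;\R^3)$ a change of variables gives
\[
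E(v\circ\phi_s^{-1})=E(v)+sB(v)+O(s^2)E(v),\qquad B(v):=-4\re\int_D(v_\zeta\cdot v_\zeta)\,Y_{\bar\zeta}.
\]
The maps $v_s:=u_{\sigma_s}\circ\phi_s$ are normalized elements of $\Acal_\sigma$ with $E(v_s)\le(1+C\abs s)e(\sigma)$. Therefore $v_s\to u$ in $H^1$ as $s\to0$. Moreover
\[
e(\sigma)\ge e(\sigma_s)=E(v_s)+sB(v_s)+O(s^2)\ge e(\sigma)+sB(v_s)+O(s^2).
\]
Letting $s\to0$ from both sides gives $B(u)=0$. By the symmetries and the Cauchy--Pompeiu formula, $B(u)=4\pi\operatorname{Res}_tq$.

Thus $q$ is holomorphic on the unit disc. On $S$ the tangential derivative of $u$ is orthogonal to $\partial_\nu u=wu$, which means that $\zeta^2q$ is real on the unit circle. So $\zeta^2q$ is constant. It vanishes at $0$, and hence $q\equiv0$.

Since $n(\sigma)=N\ge2$, there is an interval between two consecutive jumps; let $\pm$ be its label. On this interval $\partial_\eta y_\pm>0$, by Lemma \ref{pos} and the Hopf lemma. If $z\equiv0$, conformality forces $\partial_\xi x_{\pm\alpha/2}\ne0$ throughout the interval. This contradicts Rolle's theorem, since $f$ vanishes at both ends.
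\end{proof}

\section{Embeddedness}
\label{S:emb}

We show that $u(\Dbar)$ is a graph over a region of the plane $\{y=0\}$.

\subsection*{The height function}

\begin{lemma}[Absence of critical points]
\label{height}
The function $z$ is smooth on $\Dbar$ in the coordinate $\zeta$. It satisfies $\nabla z\ne0$ on $\Dbar$ and $z_\xi>0$ on $I$.
\end{lemma}

\begin{proof}
The even extension of $z$ across $I$ is harmonic on the unit disc, since the jumps are removable singularities. It is smooth up to the circle. The harmonic function $\xi z_\xi+\eta z_\eta$ vanishes on $\{\xi=0\}$ and equals $wz>0$ on the open right semicircle. It is therefore positive wherever $\xi>0$. As $z$ is odd in $\xi$, this proves the claims off $\{\xi=0\}$.

The Hopf lemma gives $z_\xi(i\eta)>0$ for $\abs\eta<1$. Finally, we have just seen that $z(\zeta)\ge z(\zeta/2)$ for $\xi\ge0$, with equality at $\zeta=i$. Differentiating along the circle gives $z_\xi(i)\ge\frac12z_\xi(i/2)>0$.
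\end{proof}

On $\{\sigma=\pm\}$ the vector $u_\eta$ is normal to $\ell_\pm\times\R$ and $\partial_\eta y_\pm\ge0$. Hence for $\abs\varphi\le\alpha/2$
\begin{equation}
\label{edge}
z_\eta=0\quad\text{and}\quad\partial_\eta x_\varphi=\sin\bigl(\tfrac\alpha2\mp\varphi\bigr)\,\partial_\eta y_\pm\ge0\qquad\text{on }\{\sigma=\pm\}.
\end{equation}

\begin{lemma}[Monotonicity along the free boundary]
\label{mono}
For $\abs\varphi\le\alpha/2$ the function $\vartheta\mapsto(x_\varphi/z)(e^{i\vartheta})$ is strictly increasing on $[0,\pi/2)$. The function $\vartheta\mapsto z(e^{i\vartheta})$ is strictly decreasing on $[0,\pi]$.
\end{lemma}

\begin{proof}
Let $K:=\Dbar\cap\{\xi\ge0\}$ and $\Gamma:=\Dbar\cap\{\xi=0\}$. Suppose that the first function fails to be nondecreasing. Then there are $c>0$ and $0<\vartheta_1<\vartheta_2<\pi/2$ such that $h:=x_\varphi-cz$ is positive at $p_1:=e^{i\vartheta_1}$ and negative at $p_2:=e^{i\vartheta_2}$. Let $U_j$ be the component of $K\cap\{h\ne0\}$ containing $p_j$. Since $h\ge0$ on $\Gamma$, the set $U_2$ misses $\Gamma$.

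We claim that $U_1$ meets $\Gamma$ and that $U_2$ meets $I$. If the claim fails for $U_j$, let $\psi$ equal $h$ on $U_j$ and $0$ on the rest of $K$. Then $\psi$ is of class $H^1$ and vanishes on $\Gamma$. Also $\psi\ge0$ on $I\cap K$, because $h>0$ on $U_1$ if $j=1$, and because $U_2$ misses $I$ if $j=2$. Green's formula, which is valid by \eqref{vertex}, together with \eqref{edge} gives
\[
\int_K\abs{\nabla\psi}^2=\int_K\nabla h\cdot\nabla\psi=\int_{S\cap K}w\psi^2-\int_{I\cap K}\psi\,\partial_\eta x_\varphi\le\int_{S\cap K}w\psi^2 .
\]
By Proposition \ref{unique}(i) and (ii), the odd extension of $\psi$ is a multiple of $z$. This is impossible, because $\psi$ vanishes at exactly one of $p_1,p_2$ while $z$ is positive at both. The claim follows.

So there is a path in $U_1$ from $p_1$ to $\Gamma$, and a path in $U_2$ from $p_2$ to $I$. Along $\partial K$ the cyclic order is $I,p_1,p_2,\Gamma$. The two paths must therefore cross, a contradiction.

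Thus $x_\varphi/z$ is nondecreasing. If it were equal to a constant $c$ on an arc, the harmonic function $x_\varphi-cz$ would have zero Cauchy data there and would vanish identically. But its value at $i$ is positive, by Lemma \ref{pos}. This proves the first assertion.

Since $f\in W$, we have $\abs f/z=\max_{\abs\varphi\le\alpha/2}x_\varphi/z$, which is then strictly increasing too. The second assertion follows, because $\abs f^2+z^2=1$ on $S$ and $z$ is odd.
\end{proof}

\subsection*{The graph property}

\begin{prop}[Embeddedness]
\label{emb}
The map $u:M_\sigma\to\B^3$ is an embedding.
\end{prop}

\begin{proof}
\emph{Step 1: $u$ is an immersion.} By conformality it suffices to show $du\ne0$. Away from the jumps this is Lemma \ref{height}. At a jump, the $m$ copies of $\Dbar$ for which $\mathfrak gW\subset\{y_+\ge0\}$ fill a half disc in the local coordinate. On this half disc $y_+$ is harmonic, nonnegative, and not identically zero, and it vanishes at the jump. The Hopf lemma gives $dy_+\ne0$ there.

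\emph{Step 2: the Jacobian $J:=z_\xi x_\eta-z_\eta x_\xi$ is positive on $D$.} On $I$, away from the jumps, $J\ge0$ by Lemma \ref{height} and \eqref{edge} with $\varphi=0$. On $S$, equation \eqref{EL} gives $J=w(zx_\vartheta-xz_\vartheta)$. This is nonnegative by Lemma \ref{mono} and the symmetry $J\circ\iota=J$. At $i$ it equals $wxz_\xi>0$.

By Lemma \ref{height} the function
\[
H:=J/\abs{\nabla z}^2=-\im(x_\zeta/z_\zeta)
\]
is harmonic on $D$ and continuous on $\Dbar$ except at the jumps $t_1,\dots,t_N$. Near $t_j$ it is $O(\abs{\zeta-t_j}^{\frac1m-1})$. Fix $\gamma\in(1-\frac1m,1)$. The harmonic function $\re\,(-i(\zeta-t_j))^{-\gamma}$ is at least $\cos(\gamma\pi/2)\abs{\zeta-t_j}^{-\gamma}$ on $D$. The maximum principle therefore gives
\[
H+\epsilon\sum_{j}\re\,(-i(\zeta-t_j))^{-\gamma}\ge0\qquad\text{on $D$, for every }\epsilon>0 .
\]
Hence $H\ge0$. Since $H(i)>0$, we conclude that $H>0$ on $D$.

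\emph{Step 3: $(x,z)$ is injective on $\Dbar$.} The function $z$ is strictly monotone along both $I$ and $S$, and it attains its extreme values only at $\pm1$. For $\abs c<z(1)$ the set $\{z=c\}$ therefore meets $\partial D$ in exactly two points. It meets $D$ in a nonempty, properly embedded $1$-manifold, and each end of this manifold converges to one of the two points. By the maximum principle $\{z=c\}$ contains no Jordan curve. It is thus a single arc joining the two points. By Step 2, $x$ is strictly monotone along this arc.

\emph{Step 4: $u$ is injective on $M_\sigma$.} Suppose that $\mathfrak gu(\zeta)=\mathfrak g'u(\zeta')$, with $\mathfrak g,\mathfrak g'\in\Grp^+$ and $\zeta,\zeta'\in\Dbar$. Each orbit meets $W\times\R$ once, so $u(\zeta)=u(\zeta')$. By Step 3, $\zeta=\zeta'$. By Lemma \ref{pos} the stabilizer of $u(\zeta)$ in $\Grp^+$ is trivial if $\zeta\notin I$, is generated by $\refl_\pm$ if $\sigma(\zeta)=\pm$, and is all of $\Grp^+$ if $\zeta$ is a jump. In each case $(\mathfrak g,\zeta)\sim(\mathfrak g',\zeta)$.
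\end{proof}

\section{Energy estimates}
\label{S:en}

We write $e[m,N]:=\max_{\Lab}e$ and $\beta[m,N]:=\arctan(N\alpha/2)$. For $\beta\in(0,\pi/2]$ consider the circular segment
\[
\Lambda_\beta:=\{a+ib : a^2+b^2<1,\ b>\cos\beta\}.
\]
Its area is $\beta-\sin\beta\cos\beta$. It is bounded by an arc $S_\beta$ of length $2\beta$ and by a chord $I_\beta$.

\subsection*{The lower bound}

If $h$ is a positive harmonic function near the closure of a bounded Lipschitz domain $U$, and $\psi\in H^1(U)$, then Picone's identity reads
\[
\int_U\abs{\nabla\psi}^2-\int_{\partial U}\frac{\partial_\nu h}{h}\psi^2=\int_Uh^2\abs{\nabla(\psi/h)}^2 .
\]
Taking $h=b$, for $\beta<\pi/2$, gives
\begin{equation}
\label{pic1}
\int_{\Lambda_\beta}\abs{\nabla\psi}^2+\frac1{\cos\beta}\int_{I_\beta}\psi^2\ge\int_{S_\beta}\psi^2 .
\end{equation}
Taking $h=a+\epsilon$ on $\Lambda_\beta\cap\{a>0\}$ and letting $\epsilon\to0$ gives, for $\beta\le\pi/2$,
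\begin{equation}
\label{pic2}
\int_{\Lambda_\beta}\abs{\nabla\psi}^2\ge\int_{S_\beta}\psi^2\qquad\text{whenever $\psi$ is odd in $a$}.
\end{equation}
By Fatou's lemma, equality holds in \eqref{pic2} only for multiples of $a$.

\begin{prop}[Lower bound for the energy]
\label{lower}
We have $e[m,N]\ge\beta[m,N]$.
\end{prop}

\begin{proof}
Let $\beta=\beta[m,N]$. Divide $I_\beta$ into $N$ equal open intervals $A_j$. Each has length $\frac2N\sin\beta=\alpha\cos\beta$. Attach to $\Lambda_\beta$ the disjoint half strips $T_j:=A_j-i[0,\infty)$. The result is a simply connected domain $\Omega$, in which adjacent strips are separated by slits.

Map $D$ conformally onto $\Omega$, sending $1,i,-1$ to the right endpoint, the midpoint, and the left endpoint of $S_\beta$. This map commutes with $\iota$ and takes $S$ to $S_\beta$. The ends of the strips correspond to $N$ symmetrically placed points of $(-1,1)$. Let $\sigma'\in\Lab$ have its jumps at these points, and regard $u_{\sigma'}=(f',z')$ as a map on $\Omega$.

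The two sides of $T_j$ carry opposite labels. An exponential map, composed with a reflection if necessary, takes $T_j$ to the unit sector of $W$ and takes the side labelled $\pm$ into $\ell_\pm$. There $f'$ extends to a $\Grp^+$-equivariant $H^1$ map of the unit disc, which has mean zero on the unit circle. By Fourier expansion its Dirichlet integral is at least the integral of $\abs{f'}^2$ over the circle. In other words,
\[
\int_{T_j}\abs{\nabla f'}^2\ge\frac1{\cos\beta}\int_{A_j}\abs{f'}^2 .
\]
We sum over $j$, apply \eqref{pic1} to the components of $f'$, and apply \eqref{pic2} to $z'$. The result is
\[
2e(\sigma')\ge\int_{S_\beta}\bigl(\abs{f'}^2+z'^2\bigr)=2\beta .\qedhere
\]
\end{proof}

\subsection*{The upper bounds}

Let $\Psi_\beta:D\to\Lambda_\beta$ be the conformal map which commutes with $\iota$ and takes $S$ to $S_\beta$. It is continuous on $\Dbar$, and $\Psi_{\pi/2}$ is the identity. Through $\Psi_\beta$ we regard $a$ and $b$ as functions on $\Dbar$.

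\begin{prop}[Upper bounds for the energy]
\label{upper}
\begin{enumerate}[(i)]
\item $e[m,N]<\frac12\min\{\pi,N\alpha\}$.
\item Consider a sequence with $m+N\to\infty$ and $\beta[m,N]\to\beta\in(0,\pi/2]$. For the corresponding maximizers $\sigma$ there are maps $v\in\Acal_\sigma$ with vertical component $a$ and $\limsup E(v)\le\beta$. In particular $e[m,N]\to\beta$.
\end{enumerate}
\end{prop}

\begin{proof}
Extend $\sigma$ to $\R$ by $\sigma(1/\xi)=\sigma(\xi)$. Let $\Theta$ be the bounded harmonic function on the upper half plane which equals $\pi$ on $\{\sigma=+\}$ and $0$ on $\{\sigma=-\}$. Let $R$ be the holomorphic function with $\arg R=\Theta$ and $\abs{R(i)}=1$.

Then $R$ is rational, with simple zeros and poles alternating among the $2N$ points $t_j,1/t_j\in\R\cup\{\infty\}$. It maps the upper half plane onto itself with degree $N$. By the symmetries of $\Theta$, the function $\log\abs R$ is odd under $\zeta\mapsto1/\bar\zeta$, and so vanishes on $S$. Its absolute value is invariant under $\iota$. For $\kappa\ge0$ define
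\[
F_\kappa:=\exp\Bigl(-\max\bigl\{\tfrac1m\abs{\log\abs R}-\kappa,\,0\bigr\}+\tfrac im\bigl(\Theta-\tfrac\pi2\bigr)\Bigr).
\]
The map $\frac1m\log R$ covers the strip $\R\times(0,\alpha)$ with degree $N$, and by the inversion symmetry $D$ carries half of the energy of $F_\kappa$. Computing on the strip, we find
\begin{equation}
\label{Fen}
\int_{D\cap\{\abs{F_\kappa}=1\}}\abs{\nabla F_\kappa}^2=\kappa N\alpha,\qquad
\int_{D\cap\{\abs{F_\kappa}<1\}}\abs{\nabla F_\kappa}^2=N\alpha .
\end{equation}
Thus $(F_\kappa,0)$ is a normalized element of $\Acal_\sigma$.

The normalized maps $(\eta,\xi)$ and $(F_0,0)$ have energies $\pi/2$ and $N\alpha/2$. Neither equals $u$, by Lemma \ref{pos} and Proposition \ref{conf} respectively. Uniqueness gives (i).

If $\beta=\pi/2$ in (ii), take $v=(\eta,\xi)$. Otherwise $m\to\infty$ and $N\alpha\to2\tan\beta$. In this case take $v:=(bF,a)\in\Acal_\sigma$, where $F:=F_\kappa$ with $\kappa=m^{-1/2}$.

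By the Schwarz--Pick lemma, $\abs{\log\abs{R(\zeta)}}$ is at most the hyperbolic distance from $\zeta$ to $i$ in the upper half plane. On $U:=D\cap\{\abs F<1\}$ this distance thus exceeds $\sqrt m$. Hence $U\subset\{\eta<\delta_m\}$ with $\delta_m\to0$. Since $b=\cos\beta$ on $I$, equation \eqref{Fen} gives
\[
\|\nabla(bF)\|_{L^2(U)}\le\|\nabla b\|_{L^2(U)}+\sqrt{N\alpha}\,\sup_Ub=\sqrt{2\tan\beta}\,\cos\beta+o(1).
\]
Off $U$ we have $\abs{\nabla(bF)}^2=\abs{\nabla b}^2+b^2\abs{\nabla F}^2$, and the last term has integral at most $\kappa N\alpha=o(1)$. Therefore
\[
E(v)\le\abs{\Lambda_\beta}+\sin\beta\cos\beta+o(1)=\beta+o(1).
\]
Together with Proposition \ref{lower} this proves (ii).
\end{proof}

\section{The main theorem}
\label{end}

\subsection*{Limits of the fundamental piece}

We place $\Lambda_\beta$ in the half plane $\{y=0,\ x\ge0\}\subset\R^3$ by setting $(x,z)=(b,a)$. For $\beta<\pi/2$ let $H_\beta$ be the $2$-varifold whose planes are all horizontal and whose weight measure is
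\[
\frac{x\,dx\,dz}{\cos\beta}\qquad\text{on the rectangle }\{y=0,\ 0\le x\le\cos\beta,\ \abs z\le\sin\beta\}.
\]
Set $H_{\pi/2}:=0$. Let $V_\beta$ be the average of $\Lambda_\beta+H_\beta$ over all rotations about the $z$-axis. Thus $V_\beta$ is a superposition of meridian copies of $\Lambda_\beta$ and of horizontal discs of radius $\cos\beta$. Its support is $\B^3\cap\{\abs z\le\sin\beta\}$.

By Propositions \ref{exist}, \ref{conf}, and \ref{emb}, $P:=u(\Dbar)$ is a minimal surface meeting the sphere and the planes $\ell_\pm\times\R$ orthogonally. For smooth $g$ and an integer $k\ge0$, the vector field $X(f,z):=g(z)\abs f^{2k}(f,0)$ on $\R^3$ is tangent to these planes. The first variation formula therefore gives
\begin{equation}
\label{fv}
\int_P\operatorname{div}_PX=\int_Sw\,g(z)\abs f^{2k+2}.
\end{equation}
On a horizontal plane the divergence of $X$ is $(2k+2)g(z)\abs f^{2k}$.

\begin{lemma}[Limit of the fundamental piece]
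\label{limit}
Consider a sequence with $m+N\to\infty$ and $\beta[m,N]\to\beta\in(0,\pi/2]$. Assume that $m\to\infty$ or that every $N$ is odd. Then $P\to\Lambda_\beta+H_\beta$ as varifolds.
\end{lemma}

\begin{proof}
We suppress the index of the sequence and pass to subsequences freely.

\emph{Step 1: the weights converge.} Let $w_\infty:=\abs{\Psi_\beta'}$ on $S$. For the maps $v$ of Proposition \ref{upper}(ii), equation \eqref{Q} gives $Q(v)\to0$. Since $Q\ge0$ on both subspaces, also $Q((0,a))\to0$. For a smooth function $\psi$ which is odd in $\xi$, the Cauchy--Schwarz inequality for $Q$ then yields
\[
\int_S(w_\infty-w)\,a\psi=\int_D\nabla a\cdot\nabla\psi-\int_Swa\psi\longrightarrow0 .
\]
So every weak limit of the $\iota$-invariant measures $w\,d\vartheta$ agrees with $w_\infty\,d\vartheta$ away from $i$. Both measures have mass $2\beta$, by \eqref{EL}. Hence $w\,d\vartheta\to w_\infty\,d\vartheta$ weakly.

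\emph{Step 2: the maps converge.} By conformality $u|_S$ has speed $w$, and the limit measure has no atoms. The maps $u|_S$ are therefore equicontinuous. We may assume that $u\to u_\infty=(f_\infty,z_\infty)$ uniformly on $S$, weakly in $H^1$, and smoothly on compact subsets of $D$. By \eqref{pic2},
\begin{equation}
\label{zstrong}
\int_D\abs{\nabla z_\infty}^2\le\lim\int_D\abs{\nabla z}^2=\lim\int_Swz^2=\int_Sw_\infty z_\infty^2\le\int_D\abs{\nabla z_\infty}^2 .
\end{equation}
Thus equality holds throughout, and $z_\infty=ca$ with $c\ge0$. Passing to the limit in the equation for $f$ gives
\begin{equation}
\label{flim}
\int_D\nabla f_\infty\cdot\nabla\psi=\int_Sw_\infty f_\infty\psi\qquad\text{for all smooth $\psi$ vanishing on }I .
\end{equation}

Suppose $\beta<\pi/2$. Then $m\to\infty$, so $f_\infty$ is real and nonnegative. Since $u_\infty$ is weakly conformal, $f_\infty=\pm cb+c_0$ for a constant $c_0$. Equation \eqref{flim} forces $c_0=0$. Then $\abs{u_\infty}=1$ on $S$ gives $u_\infty=(b,a)$.

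Suppose $\beta=\pi/2$, so that $w_\infty=1$. Taking $\psi=\eta$ in \eqref{flim} and integrating by parts gives $\int_If_\infty=0$. Since $\re f_\infty\ge\abs{f_\infty}/\sqrt2$, this means $f_\infty=0$ on $I$. By \eqref{flim} the odd extension of $f_\infty$ is then a Steklov eigenfunction of the unit disc with eigenvalue $1$. So $f_\infty=c'\eta$ with $c'\in\C$, and the constraint gives $\abs{c'}=c=1$. If $m\to\infty$, then $c'=1$ because $W$ shrinks to a ray. If $N$ is odd, then $f(i)=1$ by symmetry, and again $c'=1$. So $u_\infty=(b,a)$ in this case too.

\emph{Step 3: the varifolds converge.} By the smooth interior convergence, $P\to\Lambda_\beta+V'$ for some varifold $V'$. Its mass is $\beta-\abs{\Lambda_\beta}$, which vanishes if $\beta=\pi/2$.

Let $\beta<\pi/2$. Then $V'$ is supported in $\{y=0,\ x\ge0\}$. By \eqref{zstrong} the integral over $P$ of the squared tangential gradient of $z$ converges to the same integral over $\Lambda_\beta$. Hence all planes of $V'$ are horizontal. We pass to the limit in \eqref{fv} and apply the divergence theorem on $\Lambda_\beta$. The integrals over $S_\beta$ cancel, leaving
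\[
(2k+2)\int g(z)\,x^{2k}\,d\|V'\|=\cos^{2k+1}\beta\int_{-\sin\beta}^{\sin\beta}g(z)\,dz .
\]
These moments determine $\|V'\|$, and they are the moments of $\|H_\beta\|$.
\end{proof}

\subsection*{The main theorem}

\begin{theorem}[Main Theorem]
\label{mainthm}
Let $m,N\ge2$ be integers, with $m\ge3$ if $N$ is even, and let $\sigma$ maximize $e$ on $\Lab$. Then $\Sigma=\Sigma[m,N]:=u_\sigma(M_\sigma)$ is a compact, connected, properly embedded, two-sided, $\Grp$-invariant free boundary minimal surface in $\B^3$. It meets the $z$-axis in exactly $N$ points and has the following properties, where convergence of surfaces is in the sense of varifolds.
\begin{enumerate}[(i)]
\item For odd $N$ it has connected boundary and genus $\frac12(m-1)(N-1)$. For even $N$ it has $m$ boundary components and genus $\frac12(m-1)(N-2)$.
\item $2m\arctan\frac{\pi N}{2m}\le\abs\Sigma<\pi\min\{m,N\}$, and the ratio of $\abs\Sigma$ to the lower bound tends to $1$ as $m+N\to\infty$.
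\item If $N/m\to0$, then $\frac1N\Sigma\to\B^2$ and $\frac1N\abs{\partial\Sigma}\to2\pi$.
\item If $m$ is fixed and $N\to\infty$ through odd values, then $\Sigma$ converges to the union of the $m$ discs $\B^3\cap(e^{ij\alpha}\R\times\R)$, $0\le j<m$.
\item If $m\to\infty$ and $\arctan\frac{\pi N}{2m}\to\beta\in(0,\pi/2]$, then $\frac1{2m}\Sigma\to V_\beta$.
\end{enumerate}
\end{theorem}

\begin{proof}
A maximizer exists by Lemma \ref{usc}. By Propositions \ref{exist}, \ref{conf}, and \ref{emb}, $u=u_\sigma$ is an equivariant conformal harmonic embedding. It maps the interior of $M_\sigma$ into the open ball, and $\partial_\nu u$ is a positive multiple of $u$ along the boundary. So $\Sigma$ is a properly embedded free boundary minimal surface. Propositions \ref{full} and \ref{top} give connectedness, orientability (hence two-sidedness), and (i). By Lemma \ref{pos} the points on the axis are the images of the $N$ jumps.

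Conformality and \eqref{EL} give $\abs\Sigma=2m\,e[m,N]$ and $\abs{\partial\Sigma}=2\abs\Sigma$. The inequalities in (ii) are therefore Propositions \ref{lower} and \ref{upper}(i). For the asymptotic statement it suffices to consider sequences with $\beta[m,N]\to\beta\in[0,\pi/2]$. If $\beta>0$ we apply Proposition \ref{upper}(ii). If $\beta=0$ we use $\beta[m,N]\le e[m,N]<\tan\beta[m,N]$.

For (iii), note that $\frac1N\abs{\partial\Sigma}\to2\pi$ by (ii). The curve $u(S)$ has length less than $N\alpha$ and meets $\{z=0\}$. By the maximum principle $\abs z\le N\alpha\to0$ on $\Sigma$. Consequently
\[
\int_\Sigma\abs{\nabla z}^2=\int_{\partial\Sigma}z^2=o(N).
\]
Any subsequential limit $V$ of $\frac1N\Sigma$ is thus supported in $\B^2$ and has horizontal planes. It is rotationally invariant because $m\to\infty$. Multiplying \eqref{fv}, with $g=1$, by $2m/N$ and passing to the limit gives
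\[
(2k+2)\int\abs f^{2k}\,d\|V\|=2\pi\qquad\text{for all }k\ge0 .
\]
These are the moments of Lebesgue measure on $\B^2$, so $V=\B^2$.

Finally, $\Sigma$ is the sum of the $2m$ images of $P$ under $\Grp^+$. For fixed $m$ the images of the half disc $\Lambda_{\pi/2}$ form the $m$ discs in (iv). As $m\to\infty$ the groups $\Grp^+$ equidistribute in $O(2)$, and $\Lambda_\beta+H_\beta$ is invariant under $y\mapsto-y$. So (iv) and (v) follow from Lemma \ref{limit}.
\end{proof}

\end{document}
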